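# The Lamb–Chaplygin dipole under arbitrary perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lamb–Chaplygin dipole for the Euler equations in the plane with no symmetry, sign, moment or finite-energy assumption. A perturbation of size $\delta$ in $L^1\cap L^2$, bounded in some $L^p$ with $p>2$, stays small modulo rigid motions up to time $\delta^{-5/4}/\log(1/\delta)$. In that time the dipole can travel many times around a large circle, and we derive its law of motion. For odd perturbations the bound holds for all time. We also show that the dipole is nonlinearly unstable if perturbations are measured in $L^2$ alone, even modulo the whole five-parameter family of dipoles.

## 1. Introduction

Consider
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\quad x^\perp=(-x_2,x_1).$$
For $\omega_0\in L^1\cap L^\infty(\mathbb R^2)$ there is a unique global solution, transported by an area-preserving flow $\Phi_t$ [13].

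Let $D$ be the unit disk, $(r,\alpha)$ polar coordinates, and $k$ the first positive zero of the Bessel function $J_1$. The Lamb–Chaplygin dipole is
$$\omega_L=-\frac{2k}{J_0(k)}J_1(kr)\sin\alpha\;\mathbf 1_D .$$
It gives the travelling wave $\omega_L(x-te_1)$. Let $\mathcal O$ be its orbit under translations and rotations, and let
$$\mathcal F=\{\lambda f(\cdot/\varrho): f\in\mathcal O,\ \lambda,\varrho>0\}$$
be the family of all Lamb–Chaplygin dipoles. We write $R_\theta$ for rotation by $\theta$. "Odd" means odd in $x_2$.

### Previous results

* **Odd data, nonnegative for $x_2>0$.** Orbital stability was proved by Abe–Choi [1], following Burton [5] and Burton–Nussenzveig Lopes–Lopes Filho [6]; see also Wang [11]. Abe–Choi–Jeong [2] need only closeness in $L^2$ and closeness of the impulse $\int x_2\omega_0$. Li–Song–Zhou [9] made this quantitative.
* **Odd data of either sign.** Abe–Choi–Jeong–Qin [3] proved stability for bounded data that are close in $L^2$ and have small moment $\int_{|x|>1}|x||\omega_0|$. They use the moment to control vorticity arriving from infinity.
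* **General data.** Li–Song–Zhou [9] proved spectral stability. Numero–Ventura [10] proved that the linearized flow grows at most quadratically. They also observed that $\omega_L+s\mathbf 1_D$ moves rigidly on a circle with angular velocity $s/2$. Wang [12] proved nonlinear stability when the fluid is confined to $D$.

Nonlinear stability in the plane without symmetry is stated as open in [3, 9, 10]. Numero and Ventura ask whether the dipole is stable under arbitrary perturbations in $L^1\cap L^p$, $p>2$, with distance measured in $L^2$. They suggest that solutions may drift along the family of dipoles without leaving it.

### New results

**Theorem 1 (stability).** *Let $2<p<\infty$ and $A>0$. There are $c,C>0$, depending only on $p$ and $A$, with the following property. Let $\omega_0\in L^1\cap L^\infty$ satisfy*
$$\|\omega_0\|_p\le A,\qquad \|\omega_0-\omega_L\|_1+\|\omega_0-\omega_L\|_2\le\delta,\qquad 0<\delta\le\tfrac13 .$$
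*Put $\ell=\log(1/\delta)$, $\Gamma=\int\omega_0$ and $\mu=\int_{|x|>1}|\omega_0|$, so that $|\Gamma|,\mu\le\delta$. For $N\ge1$ put*
$$\varepsilon_N=\delta+N\mu\sqrt\ell,\qquad m_N=\mu+\varepsilon_N^{4/3}\ell^{1/3},$$
*and assume*
$$N^3\ell^{5/2}\varepsilon_N\le c.\tag{1.1}$$
*Then there are $T\in(0,\infty]$ and a $C^1$ path $(X,\theta):[0,T)\to\mathbb R^2\times\mathbb R$ with $|X(0)|+|\theta(0)|\le C\delta$ such that, on $[0,T)$,*
$$\|\omega(t,X(t)+R_{\theta(t)}\,\cdot)-\omega_L\|_{L^1\cap L^2}\le C\varepsilon_N,\tag{1.2}$$
$$|X'-R_\theta e_1|\le C\varepsilon_N\sqrt\ell,\qquad \Big|\theta'-\frac\Gamma{2\pi}\Big|\le Cm_N.\tag{1.3}$$
*Either $T=\infty$ or $\int_0^T|\theta'|\,dt=N$. In particular $T\ge N/(|\Gamma|+Cm_N)$. If $\omega_0$ is odd, then $\theta\equiv0$, $X_2\equiv0$ and $T=\infty$.*

Thus the error is controlled by the total angle through which the dipole has turned, however long this takes.

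**Corollary 2.** *For $\omega_0$ as above and $\delta\le\delta_0(p,A)$, let $d(t)=\operatorname{dist}_{L^1\cap L^2}(\omega(t),\mathcal O)$.*

*(a) For every such $\omega_0$,*
$$d(t)\le C\delta\sqrt\ell\,(1+\delta t)\le C'\delta^{3/4}\qquad\text{for }0\le t\le\delta^{-5/4}/\ell .$$

*(b) If $\omega_0$ vanishes outside $D$, then $d(t)\le C\delta$ and $|\theta(t)-\Gamma t/2\pi|\le C\ell^{-2/3}$ for $0\le t\le\delta^{-4/3}/\ell$. If also $\Gamma=0$, then $d(t)\le C\delta$ for $0\le t\le\delta^{-5/3}/\ell^2$.*

*(c) If $\omega_0$ is odd, then for all $t\ge0$,*
$$\|\omega(t,\cdot+X_1(t)e_1)-\omega_L\|_{L^1\cap L^2}\le C(\delta+\mu\sqrt\ell).$$

To my knowledge, (a) and (b) are the first nonlinear stability results for this dipole in the plane without symmetry. Part (c) removes the moment hypotheses from the $L^1\cap L^2$ stability theorem of [3], and its rate is optimal up to the factor $\sqrt\ell$.

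The next theorem answers the question of [10] negatively when the initial distance is also measured in $L^2$.

**Theorem 3 (instability in $L^2$).** *There are $c_0>0$ and $\eta_n\in C_c^\infty(\mathbb R^2)$, with $\eta_n\to0$ in $H^s$ for every $s\ge0$, such that the solutions with data $\omega_L+\eta_n$ satisfy*
$$\sup_{t\ge0}\ \operatorname{dist}_{L^2}(\omega_n(t),\mathcal F)\ge c_0\qquad\text{for all large }n.$$
*The $\eta_n$ are odd and are nonnegative for $x_2>0$.*

So neither the $L^1$ hypothesis in Corollary 2(c) nor the impulse hypothesis in [2] can simply be dropped.

**What is not proved.** I do not decide whether non-symmetric perturbations that are small in $L^1\cap L^p$ stay small for infinite time. A turning dipole can return to vorticity it has shed, and the estimate loses a little at each return.

### Method

Like Cao–Wan–Wang–Zhan [7], we deduce orbital stability from the conserved quantities. They add angular momentum to Arnold's variational principle to capture a vortex moving on a circle. A dipole with nonzero circulation is such a vortex. Its impulse depends on the choice of origin, but the conserved combination
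$$\Big|\int x\,\omega\Big|^2-\int\omega\int|x|^2\omega$$
does not. We therefore place the origin where the angular momentum of the core vanishes. In that frame the impulse of the core and a localized Arnold functional change only through vorticity outside $D$.

We then show that each exterior particle contributes a bounded amount per unit of turning. Estimating such exchanges along trajectories is an idea of Abe–Jeong–Yao [4], also used in [3]. Modulation and spectral coercivity are used for odd data in [9]. Angular momentum controls a modulation parameter in a viscous problem in [8]. Theorem 3 accumulates, over many scales, the "lift-up" of one dipole by another described in [3, 4].

Constants are absolute except in Section 5, where they may depend on $p$ and $A$. The ball of radius $R$ about the origin is $B_R$.

## 2. Preliminaries

Let $Gf=-\frac1{2\pi}\log|\cdot|*f$ and $E(f)=\frac12\int fGf$. The stream function in the frame of the dipole is
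$$\Psi=G\omega_L-y_2=\begin{cases}k^{-2}\omega_L,&r\le1,\\ (r^{-1}-r)\sin\alpha,&r\ge1.\end{cases}$$
The corresponding velocity is $U=K*\omega_L-e_1=(\partial_2\Psi,-\partial_1\Psi)$.

The function $\omega_L$ is Lipschitz and $\int y_2\omega_L=2\pi$. It is orthogonal to $1$, to $y_1$, and to all homogeneous quadratic polynomials. Since $|\omega_L|\ge c\,r(1-r)|\sin\alpha|$ in $D$,
$$|\{y\in D:|\omega_L|\le\lambda\}|\le C\int_0^1\min\Big(1,\frac{\lambda}{1-r}\Big)dr\le C\lambda\log\frac1\lambda\qquad(0<\lambda\le\tfrac12).\tag{2.1}$$

For $r\ge1$ the polar components of $U$ are $-(1-r^{-2})\cos\alpha$ and $(1+r^{-2})\sin\alpha$. Hence
$$|U+e_1|=r^{-2},\qquad |U|^2=(1-r^{-2})^2+\frac{4\sin^2\alpha}{r^2}\ge\frac{4|\Psi|}{r^2}.\tag{2.2}$$
Put $\varphi=|\alpha|-y_1$, with $\alpha\in[-\pi,\pi]$. For $r\ge1$ and $y_2\ne0$ we have $|\nabla\varphi|\le2$ and
$$U\cdot\nabla\varphi=\frac{(1+r^{-2})|\sin\alpha|}{r}+1-\frac{\cos2\alpha}{r^2}\ge\frac{|\sin\alpha|}r+1-r^{-2}\ge\frac{|U|}2.\tag{2.3}$$

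We use the norm
$$[f]=\sup_z\int\frac{|f(y)|}{|y-z|}\,dy,\qquad\text{for which}\quad \|K*f\|_\infty\le[f]\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2}.\tag{2.4}$$
If $f$ is supported in $B_6$ and $\xi$ vanishes in $B_5$, then
$$\int|f|\,\big|K*\xi-(K*\xi)(0)\big|\,dy\le C[f]\int\frac{|\xi(z)|}{|z|^2}\,dz.\tag{2.5}$$
Indeed, $|K(y-z)-K(-z)|=|y|/(2\pi|z||y-z|)$, and $\int|f(y)||y-z|^{-1}dy\le12[f]/|z|$. The last bound is immediate for $|z|\le12$. For $|z|\ge12$ it follows from $\|f\|_1\le6[f]$.

**Lemma 4.** *Let $\mathcal T=\{1,\ y_1,\ y_2,\ |y|^2,\ y_1y_2,\ |\omega_L|\}$. For $f\in L^2(D)$, extended by zero,*
$$c\|f\|_2^2\le\frac{\|f\|_2^2}{2k^2}-E(f)+C\sum_{h\in\mathcal T}\Big(\int fh\Big)^2.$$

*Proof.* Let $Q_D(f)=\|f\|_2^2/(2k^2)-E(f)$, and let $Y\subset L^2(D)$ be the orthogonal complement of the affine functions. The compression of $G$ to $Y$ is compact and self-adjoint, and it preserves angular Fourier modes.

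An eigenfunction with positive eigenvalue $s^{-2}$ satisfies $Gf=s^{-2}f+\text{affine}$ in $D$. So $-\Delta f=s^2f$, and in mode $n$ its radial factor is $J_n(sr)$. There are three cases (compare [9, 10]).

* If $n=0$, then $\int f=0$ gives $J_1(s)=0$.
* If $n=1$, then $\int yf=0$ gives $J_2(s)=0$.
* If $n\ge2$, there is no affine term, and outside $D$ the radial factor of $Gf$ is a multiple of $r^{-n}$. Matching at $r=1$ gives $0=sJ_n'(s)+nJ_n(s)=sJ_{n-1}(s)$.

The first positive zero of $J_n$ increases strictly with $n$. Thus $s\ge k$, so $Q_D\ge0$ on $Y$, and its null vectors have the form
$$f=c_1J_0(kr)+c_2J_2(kr)\sin2\alpha+c_3J_2(kr)\cos2\alpha .$$
Both $J_1(kr)$ and $J_2(kr)$ are positive for $0<r<1$, and $J_2(k)>0$. Since $\int_0^1r^3J_0(kr)\,dr=-2J_2(k)/k^2$, orthogonality to $|y|^2$ forces $c_1=0$. Orthogonality to $y_1y_2$ forces $c_2=0$. Since $\int_0^{2\pi}|\sin\alpha|\cos2\alpha\,d\alpha=-4/3$, orthogonality to $|\omega_L|$ then forces $c_3=0$.

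So $Q_D$ is positive definite on $\mathcal T^\perp$. It is given by a positive multiple of the identity minus a compact operator, so it is coercive there. Decomposing $f$ along $\mathcal T^\perp\oplus\operatorname{span}\mathcal T$ and using Young's inequality finishes the proof. ∎

## 3. The moving frame

### Choice of frame

Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B_5$ and supported in $B_6$. For a $C^1$ path $(X,\theta)$ set
$$w(t,y)=\omega(t,X+R_\theta y),\qquad \eta=w-\omega_L,\qquad v=K*\eta,\qquad a=R_\theta^{-1}X'-e_1 .$$
Then
$$\partial_tw+\operatorname{div}(Vw)=0,\qquad V=U+v-a-\theta'y^\perp .$$
We impose
$$\int wf_j=0,\qquad (f_1,f_2,f_3)=(\chi y_1,\ \chi|y|^2,\ \chi y_1y_2).\tag{3.1}$$

These integrals are $C^1$ functions of $(t,X,\theta)$. Up to sign, their derivative along an infinitesimal rigid motion $b+\vartheta y^\perp$ is $\int w\,(b+\vartheta y^\perp)\cdot\nabla f_j$. At $w=\omega_L$ this is the invertible map
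$$(b,\vartheta)\mapsto(-2\pi\vartheta,\ 4\pi b_2,\ 2\pi b_1).\tag{3.2}$$
It remains uniformly invertible for $\|\eta\|_2\le\varepsilon_*$, where $\varepsilon_*$ is a small absolute constant.

Suppose $\|\omega_0-\omega_L\|_2$ is small. The implicit function theorem gives a unique small $(X(0),\theta(0))$ satisfying (3.1), and
$$|X(0)|+|\theta(0)|+\|\eta(0)\|_2\le C\|\omega_0-\omega_L\|_2 .\tag{3.3}$$
It also continues this solution locally as a $C^1$ path. Differentiating (3.1) and using $\int\omega_LU\cdot\nabla f_j=0$ gives
$$\int w\,(a+\theta'y^\perp)\cdot\nabla f_j=\int(wv+\eta U)\cdot\nabla f_j .$$
Therefore
$$|a|+|\theta'|\le C(\|\eta\|_2+[\eta]).\tag{3.4}$$
The right side is bounded for a Yudovich solution, so the path continues uniquely as long as $\|\eta\|_2<\varepsilon_*$.

If $\omega$ is odd, then $(X_1,-X_2,-\theta)$ also solves (3.1). Uniqueness gives $X_2=\theta=0$.

For the rest of this section and in Section 4, assume that for a constant $M>0$,
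$$\|\eta\|_2+[\eta]+|a|+7|\theta'|\le M\le10^{-3}.\tag{H}$$
In particular $|V-U|\le M$ on $B_7$. Define
$$\Sigma=\{1\le r\le6,\ |\Psi|\ge100M\},$$
$$m(t)=\int_{r>1}|w|,\qquad F_0(t)=\int_{r\ge5}\frac{|w|}{r^2},\qquad F_1(t)=\int_\Sigma|w||U|.$$

### Impulse and angular momentum of the core

Write
$$\zeta=\chi\eta,\qquad w_c=\chi w=\omega_L+\zeta,\qquad \xi=(1-\chi)w,\qquad \gamma=\int w_c,\qquad P=\int y_2w_c .$$
By (H), $|\gamma|+|P-2\pi|\le CM$ and $P\ge\pi$. Put
$$\tilde v=K*\xi-(K*\xi)(0),\qquad \beta=a-(K*\xi)(0),\qquad S=wV\cdot\nabla\chi .$$
Then $|\beta|\le M$ and
$$\partial_tw_c+\operatorname{div}(Vw_c)=S,\qquad V=K*w_c-e_1-\beta-\theta'y^\perp+\tilde v .\tag{3.5}$$
By (H) and (2.5),
$$\|S\|_1+\int|w_c||\tilde v|\le CF_0,\qquad \int|\zeta||\tilde v|\le CMF_0 .\tag{3.6}$$

**Lemma 5.** *We have*
$$P'=-\beta_2\gamma+\int w_c\tilde v_2+\int Sy_2,\tag{3.7}$$
$$|\beta_2|+|P'|+|\theta'P-(1+\beta_1)\gamma|\le CF_0 .\tag{3.8}$$

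*Proof.* Test (3.5) with $f=y_2$, $|y|^2$ and $y_1$. In each case $\int w_c(K*w_c)\cdot\nabla f=0$ by symmetrization, because $K(y-z)\cdot(\nabla f(y)-\nabla f(z))=0$. By (3.1), the first choice gives (3.7). By (3.1) and (3.6), the other two give
$$0=-2\beta_2P+O(F_0),\qquad 0=-(1+\beta_1)\gamma+\theta'P+O(F_0).$$
These three identities imply (3.8). ∎

The bound on the sideways drift $\beta_2$ is what angular momentum provides. The general bound $|\beta_2|\le M$ would not be integrable in time.

### The localized Arnold functional

Define
$$Q(t)=\frac1{2k^2}\int_{\mathbb R^2}\eta^2-E(\zeta).$$
Let $\tau(s)=\max(-100M,\min(s,100M))$ and $Z=\chi\,\tau(\Psi)\mathbf 1_{r>1}$. Since $\Psi=0$ on $\partial D$, the function $Z$ is Lipschitz. Also $|\int wZ|\le100Mm$.

**Lemma 6.** *For almost every $t$,*
$$\Big|\frac d{dt}\Big(Q-\int wZ\Big)\Big|\le CM(F_0+F_1).$$

*Proof.* By mollification, compactly supported Lipschitz functions are admissible test functions for the transport equation. By (3.5), $\zeta$ is Lipschitz in time with values in $H^{-1}$. Its support lies in a fixed compact set, and $E$ is a bounded quadratic form on such elements of $H^{-1}$. So all quantities below are locally Lipschitz in time, and the differentiations are justified.

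Since $\|w\|_2$ is conserved and $U\cdot\nabla\Psi=0$,
$$\frac d{dt}\frac{\|\eta\|_2^2}{2k^2}=-\frac1{k^2}\frac d{dt}\int w\omega_L=-\int_Dw_c(V-U)\cdot\nabla\Psi .$$
Next,
$$\frac d{dt}E(\zeta)=\int w_cV\cdot\nabla G\zeta+\int SG\zeta,\qquad G\zeta=Gw_c-\Psi-y_2 .$$
We have $(K*w_c)\cdot\nabla Gw_c=0$. By symmetrization, $\int w_c\,b\cdot\nabla Gw_c=0$ for every infinitesimal rigid motion $b$. Hence (3.5) and (3.1) give
$$\int w_cV\cdot\nabla Gw_c=\int w_c\tilde v\cdot\nabla Gw_c,\qquad \int w_cV_2=-\beta_2\gamma+\int w_c\tilde v_2 .$$
Combining these identities,
$$Q'=\int_{r>1}w_c(V-U)\cdot\nabla\Psi-\int w_c\tilde v\cdot\nabla(\Psi+G\zeta)-\int SG\zeta-\beta_2\gamma .\tag{3.9}$$

Since $\operatorname{div}\tilde v=0$,
$$\int\omega_L\tilde v\cdot\nabla\Psi=\frac1{2k^2}\int\tilde v\cdot\nabla(\omega_L^2)=0 .$$
So the second integral in (3.9) equals $\int\zeta\tilde v\cdot\nabla\Psi+\int w_c\tilde v\cdot\nabla G\zeta$. Moreover,
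$$\|\nabla G\zeta\|_\infty+\|G\zeta\|_{L^\infty(B_6)}+|\gamma|\le CM .$$
By (3.6) and (3.8), the last three terms of (3.9) are $O(MF_0)$.

Finally,
$$\frac d{dt}\int wZ=\int_{r>1,\ |\Psi|<100M}w_c(V-U)\cdot\nabla\Psi+\int S\,\tau(\Psi),$$
and the last term is $O(MF_0)$. After subtraction, the first integral in (3.9) remains only over $\Sigma$. There it is bounded by $MF_1$, since $|\nabla\Psi|=|U|$. ∎

## 4. The contribution of one particle

Let $y(t,x)=R_{\theta(t)}^{-1}(\Phi_t(x)-X(t))$, so that $\partial_ty=V(t,y)$. Put
$$\rho=r^{-2}\mathbf 1_{r\ge5}+|U|\mathbf 1_\Sigma ,\qquad\text{so that}\quad F_0+F_1=\int|w|\rho .$$

**Lemma 7.** *Suppose (H) holds and $|\theta(t)-\theta(t_0)|\le1/100$ on $I=[t_0,t_1]$. Then every trajectory satisfies $\int_I\rho(y(t))\,dt\le C$. This integral vanishes unless $|y(t_0)|>1$ or $|y(t_1)|>1$. The constant does not depend on $M$ or on the length of $I$.*

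*Proof.* **Far from the dipole.** Let $z(t)=R_{\theta(t)-\theta(t_0)}y(t)$. Then $|z|=|y|$ and $z'=R_{\theta(t)-\theta(t_0)}(U+v-a)$. By (2.2),
$$|z'+e_1|\le\tfrac14+M+\tfrac1{100}\le\tfrac13\qquad\text{whenever }|z|\ge2.\tag{4.1}$$
In that region $z_1'\le-\frac23$, $|z'|\le\frac43$ and $|z'|\le\frac{\sqrt5}2|z_1'|$.

Consider a component of $\{t\in I:|z|>2\}$ containing neither endpoint of $I$. It starts and ends on $|z|=2$, so the path has length at most $2\sqrt5<6$ and stays in $B_5$. Thus all times with $|z|\ge5$ lie in at most two components, each containing an endpoint of $I$. Using $z_1$ as the variable on each,
$$\int_I\frac{\mathbf 1_{|y|\ge5}}{|y|^2}\,dt\le2\cdot\frac32\int_{\mathbb R}\frac{2\,ds}{25+s^2}\le C.\tag{4.2}$$

**Near the dipole.** Suppose $y(s)\in\Sigma$. Follow the trajectory forward while $1<|y|<7$ and $|\Psi|>M$. There $y_2\ne0$, and (2.2) gives $|U|\ge\frac27\sqrt M\ge8M$. By (2.3),
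$$\frac d{dt}\varphi(y)\ge\frac{|U|}2-2M\ge\frac{|U|}4,\qquad \Big|\frac d{dt}\Psi(y)\Big|=|(V-U)\cdot\nabla\Psi|\le M|U| .$$
The oscillation of $\varphi$ on $B_7$ is less than $18$. So $\int|U|\,dt\le72$ along this stretch, and $|\Psi|\ge28M$ throughout it. The stretch can therefore end only at $|y|=7$ or at time $t_1$, and it stays outside $\overline D$.

Start such a stretch at the first visit to $\Sigma$. Start another at the first visit after that stretch ends, and so on. A stretch ending at $|y|=7$ spends time at least $3/4$ in $\{6\le|y|\le7\}$. By (4.2), the number of stretches is bounded by an absolute constant. This proves the integral bound.

**The endpoints.** If the trajectory ever has $|y|\ge5$, then $|y|>2$ at an endpoint of $I$. If it visits $\Sigma$, then either it later reaches $|y|=7$, or $|y(t_1)|>1$. ∎

Multiplying by $|\omega_0(x)|$ and integrating over the particles gives
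$$\int_I(F_0+F_1)\,dt\le C\big(m(t_0)+m(t_1)\big).\tag{4.3}$$
The same inequality holds if, on both sides, $w$ is replaced by the vorticity carried by any fixed measurable set of particles.

## 5. Proof of Theorem 1 and Corollary 2

Let $\varepsilon=\Lambda\varepsilon_N$. We choose $\Lambda\ge2$ large, and then choose $c$ in (1.1) small depending on $\Lambda$. In Steps 1–4 the constants $C$ do not depend on $\Lambda$.

Let $[0,T)$ be the maximal interval on which the frame (3.1) exists and
$$\|\eta(t)\|_2<\varepsilon,\qquad \int_0^t|\theta'|<N .$$
We may assume $\varepsilon<\min(\varepsilon_*,10^{-3})$. By (3.3), $T>0$ if $\Lambda$ is large.

**Step 1: exterior mass.** Let $D_t=y(t,D)$. The particles in $D\setminus D_t$ started outside $D$, so $\|w\|_{L^2(D\setminus D_t)}\le\delta$. Hence $\|\omega_L\|_{L^2(D\setminus D_t)}\le2\varepsilon$. By area preservation, (2.1) and Chebyshev's inequality,
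$$|D_t\setminus D|=|D\setminus D_t|\le C\lambda\log\frac1\lambda+\frac{4\varepsilon^2}{\lambda^2}.$$
Take $\lambda=(\varepsilon^2/\ell)^{1/3}$. Since $\varepsilon\ge\delta$, we have $\log(1/\lambda)\le\ell$, and the right side is at most $C(\varepsilon\ell)^{2/3}$.

The particles outside $D_t$ carry total absolute vorticity $\mu$, and $w=\eta$ outside $D$. Cauchy–Schwarz on $D_t\setminus D$ gives
$$m(t)\le\bar m:=\mu+C\varepsilon^{4/3}\ell^{1/3}.$$
By (1.1), for $c$ small,
$$N\sqrt\ell\,\bar m\le N\mu\sqrt\ell+C\Lambda^{4/3}\varepsilon_N\,(N^3\ell^{5/2}\varepsilon_N)^{1/3}\le2\varepsilon_N .\tag{5.1}$$
In particular $\|\eta\|_1\le\sqrt\pi\,\varepsilon+\bar m\le C\varepsilon$.

**Step 2: hypothesis (H).** Split the integral defining $[\eta]$ at the distances $s=\delta^{p/(p-2)}$ and $1$. Hölder's inequality and conservation of $\|w\|_p$ give
$$[\eta]\le Cs^{1-2/p}\|\eta\|_p+C\sqrt{\log(1/s)}\,\|\eta\|_2+\|\eta\|_1\le C\varepsilon\sqrt\ell .$$
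By (3.4), hypothesis (H) holds with $M=C\varepsilon\sqrt\ell$. Indeed $M\le C\Lambda c\le10^{-3}$ for $c$ small.

**Step 3: almost conservation.** For $t<T$, divide $[0,t]$ into at most $101N$ intervals, on each of which $\int|\theta'|\le1/100$. By (4.3) and (5.1),
$$\int_0^t(F_0+F_1)\le CN\bar m\le C\varepsilon_N/\sqrt\ell .$$
Lemmas 5 and 6, together with (3.3), give
$$|P(t)-2\pi|\le C\varepsilon_N,\qquad Q(t)\le C\delta^2+CMN\bar m\le C\varepsilon\varepsilon_N .\tag{5.2}$$

**Step 4: coercivity.** We apply Lemma 4 to $f=\eta\mathbf 1_D$. The moments of $\zeta$ against $y_1$, $|y|^2$ and $y_1y_2$ vanish by (3.1). Also $\int y_2\zeta=P-2\pi$, and $\int\zeta=\gamma$ with $|\gamma-\Gamma|\le\bar m$. Since $\|\zeta-f\|_1\le\bar m$, the five polynomial moments of $f$ in Lemma 4 are $O(\varepsilon_N)$.

For the sixth moment we use the conserved quantity $\int w|w|$. It differs from $\int\omega_L|\omega_L|$ by $O(\delta)$. The pointwise inequality
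$$\big|\,w|w|-\omega_L|\omega_L|-2|\omega_L|\eta\,\big|\le\eta^2$$
therefore gives $\big|\int f|\omega_L|\big|\le C(\delta+\varepsilon^2)$.

Finally,
$$|E(\zeta)-E(f)|=\tfrac12\Big|\int(\zeta-f)\,G(\zeta+f)\Big|\le C\bar m\varepsilon .$$
The exterior part of $\|\eta\|_2^2$ appears in $Q$ with a positive coefficient. So Lemma 4 and (5.2) yield
$$\|\eta(t)\|_2^2\le C(\varepsilon\varepsilon_N+\varepsilon_N^2+\varepsilon^4)\le C_1\varepsilon^2(\Lambda^{-1}+\varepsilon^2).$$
Fix $\Lambda\ge8C_1$, and then take $c$ so small that $C_1\varepsilon^2\le1/8$. Then $\|\eta\|_2\le\varepsilon/2$ on $[0,T)$. By continuity and maximality, either $T=\infty$ or $\int_0^T|\theta'|=N$. Together with Step 1, this proves (1.2).

**Step 5: the law of motion.** The first bound in (1.3) is $|a|\le M$. For the second, use (3.8) and
$$F_0+|\gamma-\Gamma|\le2\bar m,\qquad |\beta_1|+|P-2\pi|\le CM .$$
These give $|\theta'-\Gamma/2\pi|\le C(\bar m+M\delta)$. Now $\bar m\le Cm_N$, and by (1.1),
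$$M\delta\le C\varepsilon_N^2\sqrt\ell\le C\varepsilon_N^{4/3}\ell^{1/3}.$$
This proves (1.3) and the lower bound on $T$. For odd data we saw that $X_2=\theta=0$, so $T=\infty$. ∎

*Proof of Corollary 2.* (a) Given $t\le\delta^{-5/4}/\ell$, take $N=(1+2C)(1+\delta t)$, with $C$ from Theorem 1. Then $N=O(\delta^{-1/4}/\ell)$ and
$$\varepsilon_N\le2N\delta\sqrt\ell=O(\delta^{3/4}\ell^{-1/2}).$$
The left side of (1.1) is $O(1/\ell)$, and $m_N\le2\delta$ for small $\delta$. Hence $T\ge N/((1+2C)\delta)>t$.

(b) Here $\varepsilon_N=\delta$ and $m_N=\delta^{4/3}\ell^{1/3}$. Take $N=c^{1/3}\delta^{-1/3}\ell^{-5/6}$. Then $T\ge c'\delta^{-4/3}\ell^{-5/6}$, and $T\ge c'\delta^{-5/3}\ell^{-7/6}$ if $\Gamma=0$. Integrating (1.3) gives the estimate for $\theta$.

(c) Take $N=1$. ∎

## 6. Proof of Theorem 3

Fix a nonzero odd $b\in C_c^\infty(\mathbb R^2)$ whose restriction to the upper half-plane is nonnegative and supported in the unit disk centred at $(-3,3)$. For a small constant $\kappa>0$, fixed in Step 2, set
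$$\eta_n(x)=\frac\kappa n\sum_{j=n+1}^{2n}2^{-j}b(2^{-j}x).$$
The summands have disjoint supports and equal $L^2$ norms. Thus $\|\eta_n\|_{H^s}\le C_s\kappa/\sqrt n\to0$.

Suppose the theorem fails for this sequence. Then $\sup_{t\ge0}\operatorname{dist}_{L^2}(\omega_n(t),\mathcal F)\to0$ along a subsequence, to which we pass.

**Step 1: the frame exists for all time.** Let $f^*$ denote the symmetric decreasing rearrangement of $|f|$. Rearrangement is a contraction in $L^2$, and $\omega_n(t)^*$ is independent of $t$. So if $f\in\mathcal F$ has parameters $(\lambda,\varrho)$, then
$$\|\lambda\omega_L^*(\cdot/\varrho)-\omega_L^*\|_2\le\|f-\omega_n(t)\|_2+\|\eta_n\|_2 .$$
If the left side tends to zero, then $(\lambda,\varrho)\to(1,1)$. To see this, note that the norms give $\lambda\varrho\to1$. The cases $\varrho\to0$ and $\varrho\to\infty$ would give weak convergence to zero, and any other limit is identified by its support. Consequently
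$$\varepsilon:=\|\eta_n\|_2+\sup_{t\ge0}\operatorname{dist}_{L^2}(\omega_n(t),\mathcal O)\to0 .$$

Use the frame (3.1) for $\omega_n$. By oddness, $X_2=\theta=0$. At any time there is a rigid motion $g$ with $\|w-\omega_L\circ g\|_2\le2\varepsilon$. As long as $\|\eta\|_2$ is below a small absolute constant, $g$ is close to the identity. This is because no other orientation-preserving rigid motion fixes $\omega_L$, and distant translates have disjoint supports.

The three moments (3.1) of $\omega_L\circ g$ are $O(\varepsilon)$. By (3.2), $g$ is within $O(\varepsilon)$ of the identity, so $\|\eta\|_2\le C\varepsilon$. By continuity, the frame exists for all $t\ge0$, and
$$\|\eta(t)\|_2+|P(t)-2\pi|\le C\varepsilon .\tag{6.1}$$

**Step 2: the perturbation stays behind the dipole.** Write $w=w^L+\bar w$, where $w^L$ and $\bar w$ are $\omega_L$ and $\eta_n$ transported by the flow. The function $w^L-\omega_L$ is uniformly bounded, vanishes outside a set of area $2\pi$, and has $L^2$ norm at most $C\varepsilon$. Hence
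$$\|w^L-\omega_L\|_1\le C\varepsilon,\qquad [w^L-\omega_L]\le C\sqrt\varepsilon .\tag{6.2}$$
The $j$th summand of $\bar w$ has $L^1$ norm $C\kappa2^j/n$ and $L^\infty$ norm $C\kappa2^{-j}/n$ at all times. Applying (2.4) to each summand gives $[\bar w]\le C\kappa$.

By (3.4), we can now fix $\kappa$ so that (H) holds with $M=10^{-3}$ for all large $n$ and all $t\ge0$. By (4.1), $\bar w$ stays supported in $\{y_1\le-12\}$. By symmetry, it stays nonnegative in the upper half-plane.

**Step 3: the impulse of the core grows.** Oddness gives $\gamma=0$. In (3.7), split $\xi=(1-\chi)w^L+\bar w$. The source $S$ involves only $w^L$. By (2.5),
$$P'=\int w_c\,(K*\bar w)_2+O(F_0^L),\qquad F_0^L=\int_{r\ge5}\frac{|w^L|}{r^2}.\tag{6.3}$$
Since $\theta\equiv0$, we can apply (4.3) to $w^L$ on any time interval. With (6.2) this gives
$$\int_0^\infty F_0^L\,dt\le C\varepsilon .\tag{6.4}$$

Write $\bar z=(z_1,-z_2)$. Oddness of $\bar w$ gives $(K*\bar w)_2(y)=y_2\,\sigma(t,y)$, where
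$$\sigma(t,y)=\frac2\pi\int_{z_2>0}\frac{(y_1-z_1)z_2}{|y-z|^2|y-\bar z|^2}\,\bar w(t,z)\,dz .$$
For $|y|\le6$ and $z_1\le-12$, the kernel is positive and comparable to its value at $y=0$. Since $y_2\omega_L\ge0$ and $\int y_2\omega_L=2\pi$,
$$\int w_c\,(K*\bar w)_2\ge(c-C\|\zeta\|_2)\,\sigma(t,0)\ge\frac c2\,\sigma(t,0)\tag{6.5}$$
for large $n$.

For $0\le t\le2^j$, estimate (4.1) keeps the upper half of the $j$th summand inside $2^j([-6,-1]\times[1,5])$. During that time it contributes at least $c\kappa2^{-j}/n$ to $\sigma(t,0)$. All contributions are nonnegative at all times. Summing over the $n$ scales,
$$\int_0^{4^n}\sigma(t,0)\,dt\ge c\kappa .$$
Together with (6.3)–(6.5), this gives $P(4^n)-P(0)\ge c\kappa-C\varepsilon$. Since $\kappa$ is fixed and $\varepsilon\to0$, this contradicts (6.1). ∎
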